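\documentclass[graybox]{svmult}
\usepackage{mathptmx,amsmath,amssymb,amsfonts}
\usepackage[english]{babel}
\usepackage{hyperref}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CAT}{\mathrm{CAT}(-1)}

\begin{document}

\title*{A Milnor--Wood Inequality and Volume Rigidity for Actions of Manifold Groups on CAT($-1$) Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Volume Rigidity for Actions on CAT($-1$) Spaces}
\institute{}
\maketitle

\abstract{We associate a volume to every isometric action of the fundamental group of a closed oriented $n$-manifold $M$ on a complete $\CAT$ space. We show that it is at most $v_n\|M\|$, where $\|M\|$ is the simplicial volume and $v_n$ is the volume of the regular ideal simplex. Our main result is the equality case: if $M$ is aspherical and $n\geq3$, a quasiconvex action on a proper space has volume $v_n\|M\|$ exactly when it preserves an isometric copy of $\HH^n$. In particular, a closed topological manifold of dimension $n\geq3$ with a locally $\CAT$ metric of volume $v_n\|M\|$ is a real hyperbolic manifold.}

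\section{Introduction}

The proof of Mostow Rigidity by Gromov and Thurston \cite[Chapter 6]{Thurston} rests on the formula $\Vol(M)=v_n\|M\|$ for closed hyperbolic manifolds. Here $v_n$ is the maximal volume of a simplex in $\overline{\HH^n}$, attained precisely by the regular ideal simplices \cite{HM}. The formula leads to volume rigidity: a representation of $\pi_1(M)$ in $\mathrm{Isom}(\HH^n)$, $n\geq3$, has volume at most $v_n\|M\|$, and only the conjugates of the lattice embedding reach this value. We refer to Dunfield \cite{Dunfield}, to Francaviglia and Klaff \cite{FK}, and to Bucher, Burger and Iozzi \cite{BBI}, whose proof by bounded cohomology is our starting point.

Besson, Courtois and Gallot \cite{BCG1,BCG2} obtained rigidity theorems of this kind for Riemannian targets of curvature at most $-1$. Their bounds involve the entropy and the volume of a metric on $M$, and give the constant $v_n\|M\|$ when that metric is hyperbolic. For a general closed manifold of curvature at most $-1$, Thurston's coning argument yields
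$$
\Vol(M)\leq\frac{\pi}{(n-1)!}\,\|M\|\,,
$$
see \cite{Gromov,IY}. Yamaguchi \cite{Yamaguchi} extended this to locally $\CAT$ pseudomanifolds and conjectured that the constant can be replaced by $v_n$ (see also \cite{FM}).

The purpose of this paper is to prove a volume rigidity theorem in which hyperbolic geometry appears only in the conclusion. The manifold carries no metric, and the target is a $\CAT$ space of arbitrary dimension and regularity.

\medskip
Let $X$ be a complete $\CAT$ space. The volume of a Lipschitz $n$-simplex $\sigma$ in $X$ is its Hausdorff measure counted with multiplicity,
$$
\Vol(\sigma):=\int_X\#\sigma^{-1}(x)\,d\mathcal H^n(x)\,.
$$
Let $M$ be a closed connected oriented $n$-manifold, $\Gamma=\pi_1(M)$, and let $\rho:\Gamma\to\mathrm{Isom}(X)$ be a homomorphism. The complex $C^{\mathrm{Lip}}_\bullet(X)$ of real Lipschitz chains is acyclic. Hence $[M]$ determines a class $\rho_*[M]$ in the homology of the coinvariants $C^{\mathrm{Lip}}_\bullet(X)_\Gamma$, and we set
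$$
\Vol(\rho):=\inf\Big\{\sum|a_i|\Vol(\sigma_i)\ \Big|\ \sum a_i\sigma_i\text{ represents }\rho_*[M]\Big\}\,.
$$
For a free and proper action this is the real mass of a homology class of $\Gamma\backslash X$. For a representation in $\mathrm{Isom}^+(\HH^n)$ it dominates the absolute value of the volume used in \cite{BBI}. We call $\rho$ \emph{quasiconvex} if its orbit maps are quasi-isometric embeddings.

\begin{theorem}\label{thm:main}
Let $M$ be a closed connected oriented manifold of dimension $n\geq3$, and let $\rho$ be an isometric action of $\pi_1(M)$ on a complete $\CAT$ space $X$. Then
\begin{equation}\label{eq:MW}
\Vol(\rho)\leq v_n\|M\|\,.
\end{equation}
Suppose that $M$ is aspherical, $X$ is proper and $\rho$ is quasiconvex. Then equality holds if and only if $\rho$ preserves a convex subset of $X$ isometric to $\HH^n$.
\end{theorem}

In the case of equality $M$ is thus homotopy equivalent to a hyperbolic manifold. We do not treat the equality case for actions that are not quasiconvex. Applying the theorem to the action by deck transformations, we obtain a characterization of hyperbolic manifolds.

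\begin{corollary}\label{cor:manifold}
Let $M$ be a closed connected oriented topological manifold of dimension $n\geq3$ with a locally $\CAT$ length metric. Then $\mathcal H^n(M)\leq v_n\|M\|$, and equality holds if and only if $M$ is isometric to a real hyperbolic manifold.
\end{corollary}

This covers Riemannian metrics of curvature at most $-1$, as well as piecewise hyperbolic metrics satisfying the link condition. The inequality is the one predicted by Yamaguchi. The equality case extends Thurston's strict degree theorem to singular targets; for Riemannian targets see \cite{BCG1}.

\begin{corollary}\label{cor:degree}
Let $M$ be as in Corollary~\ref{cor:manifold}, let $N$ be a closed connected oriented hyperbolic $n$-manifold and let $f:N\to M$ be continuous. Then $|\deg f|\,\mathcal H^n(M)\leq\Vol(N)$, with equality if and only if $M$ is hyperbolic and $f$ is homotopic to a local isometry.
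\end{corollary}

The inequality \eqref{eq:MW} comes from a comparison theorem for simplices. Given $z_0,\dots,z_n\in X$, the \emph{barycentric simplex} $[z_0,\dots,z_n]$ sends a point $t$ of the standard simplex to the minimum point of $\sum t_i\cosh d(z_i,\cdot)$. Barycentric simplices in metric spaces go back to Kleiner \cite{Kleiner}; this version is the one in \cite{AKP}, and a related straightening was used by Lafont and Schmidt \cite{LS}.

\begin{theorem}\label{thm:simplex}
In a complete $\CAT$ space, every barycentric simplex of dimension $n\geq2$ has volume at most $v_n$.
\end{theorem}

To prove it, we attach a hyperbolic simplex to almost every parameter $t$. The simplex attached to a single parameter controls an integral over all parameters, and this gives the sharp constant.

The equality case cannot be decided one simplex at a time, since a singular space may contain many regular ideal simplices without containing $\HH^n$. Nor is there a reflection group to propagate them, as in \cite{Thurston,BBI}. We look instead at the tips of the simplices of an efficient cycle. If equality holds, the tips beyond depth $T$ carry a volume of order $e^{-(n-1)T}$. Poincar\'e duality forces this volume to decay faster as soon as the critical exponent of $\rho$ exceeds $n-1$. The critical exponent is therefore $n-1$, and a theorem of Bonk and Kleiner \cite{BK} produces the hyperbolic space.

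\section{The Volume of Barycentric Simplices}\label{sec:simplices}

We use \cite{BH} for standard facts on $\CAT$ and Gromov hyperbolic spaces. In this section $n\geq2$, the points $z_0,\dots,z_n$ are fixed, and $C$ denotes constants depending only on $n$.

\subsection{Notation and Definitions}

Let $\Delta\subset\RR^{n+1}$ be the standard simplex, with vertices $e_i$ and measure $dt=dt_1\cdots dt_n$. For $t\in\RR^{n+1}_{\geq0}\smallsetminus\{0\}$ put
$$
f_i:=\cosh d(z_i,\cdot)\,,\qquad f_t:=\sum t_if_i\,,\qquad Q(t):=\inf f_t\,.
$$
Along a geodesic $\alpha:[0,l]\to X$ the $\CAT$ inequality gives
$$
\sinh(l)\,f_t(\alpha(s))\leq\sinh(l-s)\,f_t(\alpha(0))+\sinh(s)\,f_t(\alpha(l))\,.
$$
Taking $s=l/2$ shows that minimizing sequences are Cauchy, so $f_t$ has a unique minimum point $\sigma(t)$. Taking $\alpha(0)=\sigma(t)$ and $s\to0$ gives
\begin{equation}\label{eq:variance}
f_t(p)\geq Q(t)\cosh d(p,\sigma(t))\qquad(p\in X)\,.
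\end{equation}
By nearest point projection, $\sigma(t)$ lies in the closed convex hull of the $z_i$. In this section we replace $X$ by that hull, which is separable.

Let $y_i(t):=f_i(\sigma(t))$, so that $Q(t)=\langle t,y(t)\rangle$. By \eqref{eq:variance},
\begin{equation}\label{eq:two}
Q(t)\cosh d(\sigma(t),\sigma(w))\leq\langle t,y(w)\rangle\,,
\end{equation}
and by symmetrizing,
\begin{equation}\label{eq:lip}
(Q(t)+Q(w))\big(\cosh d(\sigma(t),\sigma(w))-1\big)\leq\langle t-w,y(w)-y(t)\rangle\,.
\end{equation}
If the set of vertices has diameter $D$, the $f_i$ are $\sinh(D)$-Lipschitz. As $Q\geq1$ on $\Delta$, the simplex $\sigma|_\Delta=[z_0,\dots,z_n]$ is $C\sinh(D)$-Lipschitz, and
\begin{equation}\label{eq:small}
\Vol[z_0,\dots,z_n]\leq C\sinh^n(D)\,.
\end{equation}
Barycentric simplices are compatible with faces, and by \eqref{eq:variance} they depend continuously on their vertices. The function $Q$ is concave and homogeneous of degree one. It has the continuous supergradient $y$, so $\nabla Q=y$.

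Call an interior point $w\in\Delta$ \emph{smooth} if $d(p,\sigma(\cdot))^2$ is differentiable at $w$ for every $p\in X$. Recall the quadrilateral inequality (see \cite{BN})
\begin{equation}\label{eq:quad}
\big|d(p,x')^2-d(p,x)^2-d(p',x')^2+d(p',x)^2\big|\leq2\,d(p,p')\,d(x,x')\,.
\end{equation}
It shows that smoothness need only be tested on a countable dense set of points $p$. By Rademacher's theorem almost every $w$ is smooth. At such a point $y$ is differentiable, and
$$
G_w:=-\nabla^2Q(w)/Q(w)
$$
is a nonnegative symmetric form with $w$ in its kernel. Expanding $Q$ in \eqref{eq:two} gives
\begin{equation}\label{eq:md}
d(\sigma(w+u),\sigma(w))^2\leq G_w(u,u)+o(|u|^2)\,.
\end{equation}
Let $\det G_w$ be the Gram determinant of $e_1-e_0,\dots,e_n-e_0$, and set
$$
J(w):=Q(w)^{n+1}\sqrt{\det G_w}\,,\qquad d\mu:=J\,Q^{-n-1}dt\,,\qquad I:=\int_\Delta Q^{-n-1}dt\,.
$$
By \eqref{eq:md} and Kirchheim's area formula \cite{Kirchheim},
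\begin{equation}\label{eq:area}
\Vol(\sigma|_A)\leq\mu(A)\qquad\text{for every Borel set }A\subset\Delta\,.
\end{equation}

\subsection{Comparison Simplices}

Fix a smooth point $w$ with $J(w)>0$ and let $x=\sigma(w)$. Then $G_w$ makes $E:=\RR^{n+1}/\RR w$ a Euclidean space. We realize $\HH^{n+1}$ as the hyperboloid in $\RR\times E\times\RR$, with base point $O=(1,0,0)$. The Lorentz product is normalized so that $P\cdot P'=\cosh d(P,P')$ on the hyperboloid.

\begin{lemma}\label{lem:Lambda}
There is a $1$-Lipschitz map $\Lambda:X\to\HH^{n+1}$ with $d(O,\Lambda p)=d(x,p)$ for all $p$, such that the first two components of $\sum t_i\Lambda z_i$ are
$$
L(t):=\big(\langle t,y(w)\rangle,\ Q(w)\,[t]\big)\in\RR\times E\,.
$$
\end{lemma}

\begin{proof}
Let $\ell(p)\in E$ be the gradient at $w$ of $-\frac12d(p,\sigma(\cdot))^2$ with respect to $G_w$. By \eqref{eq:quad} and \eqref{eq:md}, $\ell$ is $1$-Lipschitz and $\ell(x)=0$. If $p_s\in[x,p]$ is at distance $s\,d(x,p)$ from $x$, then
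$$
d(p_s,x')^2\leq s\,d(p,x')^2+(1-s)\,d(x,x')^2-s(1-s)\,d(x,p)^2\,,
$$
with equality for $x'=x$. Substituting $x'=\sigma(t)$ and differentiating at $w$ gives $\ell(p_s)=s\,\ell(p)$.

For $p\neq x$ let $e=\ell(p)/d(x,p)$ and $b=\sqrt{1-|e|^2}$, and define
$$
\Lambda p:=\big(\cosh d(x,p),\ \sinh d(x,p)\,e,\ \sinh d(x,p)\,b\big)\,,\qquad\Lambda x:=O\,.
$$
Let $p'\neq x$ have data $e',b'$, and let $\phi$ be the Alexandrov angle between $p$ and $p'$ at $x$. Apply the Lipschitz bound for $\ell$ to the points of $[x,p]$ and $[x,p']$ at distances $\epsilon s$ and $\epsilon s'$ from $x$. As $\epsilon\to0$ we get $|se-s'e'|^2\leq s^2+s'^2-2ss'\cos\phi$, that is
$$
2ss'\big(\cos\phi-\langle e,e'\rangle\big)\leq s^2b^2+s'^2b'^2\qquad(s,s'>0)\,.
$$
Hence $\cos\phi\leq\langle e,e'\rangle+bb'$. The $\CAT$ law of cosines now gives $\cosh d(p,p')\geq\Lambda p\cdot\Lambda p'$.

Finally, the $E$-component of $\Lambda z_i$ is the gradient of $-y_i$ at $w$. Since $-\sum t_i\,\partial_uy_i(w)=Q(w)G_w(t,u)$, the last assertion follows.\qed
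\end{proof}

Let $\widehat S_w$ be the simplex with vertices $\Lambda z_i$, viewed in the Klein model, that is in the unit ball of $E\times\RR$. Let $S_w$ be its Euclidean projection to $E$. Computing in the basis $w,e_1-e_0,\dots,e_n-e_0$ gives $|\det L|=J(w)$. So $S_w$ is nondegenerate, and the origin is an interior point of it, with barycentric coordinates
$$
s_i(w):=w_iy_i(w)/Q(w)\,.
$$
For a unit vector $e\in E$, let $(a(e)e,b(e))$, with $a(e)>0$, be the point of $\partial\widehat S_w$ above the ray through $e$. Put
$$
\kappa:=\sqrt{1+b^2/a^2}\,,\qquad U:=\frac a{\sqrt{1-a^2-b^2}}\,,\qquad q(\xi):=Q(L^{-1}(1,\xi))\quad(\xi\in S_w)\,.
$$

\begin{proposition}\label{prop:key}
With this notation,
\begin{equation}\label{eq:chain}
\begin{aligned}
J(w)\,I=\int_{S_w}q^{-n-1}d\xi
&\leq\int_{|e|=1}\int_0^{U(e)}\frac{u^{n-1}\,du\,de}{\sqrt{1+\kappa(e)^2u^2}}\\
&\leq\int_{|e|=1}\int_0^{U(e)}\frac{u^{n-1}\,du\,de}{\sqrt{1+u^2}}\leq\Vol(\widehat S_w)\leq v_n\,.
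\end{aligned}
\end{equation}
\end{proposition}

\begin{proof}
By homogeneity, $n!\,I$ is the integral of $e^{-Q}$ over the orthant. The equality follows by the linear change of variables $L$.

Fix $e$ and let $t'=L^{-1}(1,ae)$. This vector has nonnegative entries, and $\sum t_i'\Lambda z_i=(1,ae,b)$. For $0\leq r\leq a$ we have
$$
t:=L^{-1}(1,re)=\Big(1-\frac ra\Big)\frac w{Q(w)}+\frac ra\,t'\,.
$$
We bound $f_w$ by \eqref{eq:variance} and $f_{t'}$ by Lemma~\ref{lem:Lambda}. For every $p\in X$ this gives
$$
f_t(p)\geq\Big(1-\frac ra\Big)O\cdot\Lambda p+\frac ra\,(1,ae,b)\cdot\Lambda p=\Big(1,re,\frac{rb}a\Big)\cdot\Lambda p\geq\sqrt{1-\kappa^2r^2}\,.
$$
Thus $q(re)\geq\sqrt{1-\kappa^2r^2}$. Polar coordinates and the substitution $u=r/\sqrt{1-\kappa^2r^2}$ give the first inequality. The second holds because $\kappa\geq1$.

Parametrize the hyperboloid $\HH^n\subset\RR\times E$ by its $E$-component. The second double integral is then the hyperbolic volume of the star-shaped set $B=\{ue\mid 0\leq u\leq U(e)\}$. Let $\Pi:\HH^{n+1}\to\HH^n$ be the map which preserves the $E$-component. In the coordinates
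$$
\big(\sqrt{1+|\xi|^2}\cosh\vartheta,\ \xi,\ \sqrt{1+|\xi|^2}\sinh\vartheta\big)
$$
the metric of $\HH^{n+1}$ is $g_{\HH^n}+(1+|\xi|^2)d\vartheta^2$, so $\Pi$ is $1$-Lipschitz. It maps $\partial\widehat S_w$ homeomorphically onto $\partial B$, whence $\Pi(\widehat S_w)\supset B$. This is the third inequality. The last one is the theorem of Haagerup and Munkholm \cite{HM}.\qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:simplex}]
By Proposition~\ref{prop:key}, $J\leq v_n/I$ almost everywhere. By \eqref{eq:area}, $\Vol(\sigma|_\Delta)\leq\int_\Delta JQ^{-n-1}dt\leq v_n$.\qed
\end{proof}

Multiplying the $f_i$ by positive constants only reparametrizes $\Delta$ by a diagonal projective map. Under such a \emph{rescaling} the simplices $S_w$ and $\widehat S_w$, the functions $s_i$ and $JI$, and the measures $\mu$ and $Q^{-n-1}dt/I$ correspond to one another. The measure $dt/\prod t_i$ is preserved.

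For the equality case we need to know that the comparison simplices seldom degenerate. Let $|S_w|$ be the Euclidean volume of $S_w$ and put $\theta(w):=|S_w|\prod s_i(w)$, with $\theta(w):=0$ if $J(w)=0$. Let $m$ be a point within distance $C$ of the three sides of the triangle $z_0z_1z_2$.

\begin{lemma}\label{lem:thick}
We have $|S_w|\leq Ce^{-d(\sigma(w),m)}$, and $\mu\{\theta\leq\epsilon\}\leq C\sqrt\epsilon$ for every $\epsilon>0$.
\end{lemma}

\begin{proof}
Write $x=\sigma(w)$ and $l=d(x,m)$. By tree approximation, two of the points $z_0,z_1,z_2$ have Gromov product at least $l-C$ at $x$. By Lemma~\ref{lem:Lambda} the same holds for their images at $O$. These are therefore at Euclidean distance at most $Ce^{-l}$ in the Klein model, which proves the first claim.

Since $J=|\det L|=n!\,|S_w|\prod y_i$, we have $d\mu=n!\,\theta\,dt/\prod t_i$. Rescale so that $f_i(m)=1$ for all $i$. As $\log f_i$ is $1$-Lipschitz, $s_i(w)\leq\min(1,e^{2l}w_i)$. Hence
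$$
\theta(w)\leq Ce^{-l}\prod s_i(w)^{1/(2n+2)}\leq C\prod w_i^{1/(2n+2)}\,.
$$
So $\int\sqrt\theta\,dt/\prod t_i\leq C$, and the second claim follows.\qed
\end{proof}

\section{Properties of $\Vol(\rho)$}\label{sec:vol}

For a set $Z$, let $C_k(Z)$ be the real vector space with basis $Z^{k+1}$, with its usual boundary operator and its $\ell^1$-norm. Fix $o\in X$. The class $\rho_*[M]$ is the image of $[M]\in H_n(\Gamma,\RR)$ under the equivariant chain map
$$
C_\bullet(\Gamma)\longrightarrow C^{\mathrm{Lip}}_\bullet(X)\,,\qquad(\gamma_0,\dots,\gamma_k)\longmapsto[\gamma_0o,\dots,\gamma_ko]\,.
$$
The seminorm of $[M]$ in $H_n(\Gamma,\RR)$ is at most $\|M\|$, so \eqref{eq:MW} follows from Theorem~\ref{thm:simplex}.

To study equality we pass to the dual side, in the spirit of Federer \cite{Federer}. By the Hahn--Banach theorem there is a $\Gamma$-invariant linear form $\omega$ on $C_n^{\mathrm{Lip}}(X)$ which vanishes on boundaries and satisfies
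$$
|\omega(\sigma)|\leq\Vol(\sigma)\ \text{ for all }\sigma\,,\qquad\langle\omega,\rho_*[M]\rangle=\Vol(\rho)\,.
$$

\begin{lemma}\label{lem:omega}
The value $\omega(\sigma)$ is unchanged by subdivision and by orientation preserving bi-Lipschitz reparametrization, and it changes sign with the orientation. If $\sigma_\nu\to\sigma$ uniformly with bounded Lipschitz constants, then $\omega(\sigma_\nu)\to\omega(\sigma)$.
\end{lemma}

\begin{proof}
The form $\omega\circ\sigma_*$ vanishes on boundaries and on Lipschitz chains in $\partial\Delta$. Its value on a relative cycle thus depends only on the class in $H_n(\Delta,\partial\Delta)$. This proves the first assertion. For the second, use the geodesic homotopy from $\sigma_\nu$ to $\sigma$. Its restriction to $\partial\Delta\times[0,1]$ has volume tending to zero.\qed
\end{proof}

Consequently
$$
c(x_0,\dots,x_n):=\omega([x_0,\dots,x_n])
$$
is a continuous alternating $\Gamma$-invariant cocycle on $X^{n+1}$. It satisfies
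\begin{equation}\label{eq:c}
|c(x_0,\dots,x_n)|\leq\Vol[x_0,\dots,x_n]\leq v_n\,,\qquad\langle c,[M]\rangle=\Vol(\rho)\,.
\end{equation}
It will play the role of the signed volume cocycle $\Vol_n$ of $\HH^n$.

For two maps $\varphi,\psi:X\to X$, the prism operator
$$
P_{\varphi,\psi}(x_1,\dots,x_k):=\sum_{j=1}^k(-1)^{j-1}(\varphi x_1,\dots,\varphi x_j,\psi x_j,\dots,\psi x_k)
$$
satisfies $\partial P+P\partial=\psi_*-\varphi_*$. Let $\pi_R$ be the nearest point projection onto the closed ball $B(o,R)$, and define the $(n-1)$-cochain
$$
\eta_R:=c\circ P_{\pi_R,\pi_{R+1}}\,,\qquad\text{so that}\qquad\delta\eta_R=\pi_{R+1}^*c-\pi_R^*c\,.
$$
One should think of $\eta_R(z_1,\dots,z_n)$ as the volume of the slice of the simplex $(o,z_1,\dots,z_n)$ between the distances $R$ and $R+1$ from $o$. We have $|\eta_R|\leq nv_n$, and $\eta_R$ vanishes on tuples in $B(o,R)$.

\section{On the Proof of Theorem~\ref{thm:main}}

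From now on $n\geq3$, $M$ is aspherical, $X$ is proper and $\rho$ is quasiconvex. Then $\Gamma$ is a torsion free non-elementary hyperbolic group, and it acts freely and properly on $X$. We identify it with the orbit $\Gamma o$ and write $|x|=d(o,x)$. By \cite{Mineyev} we have $\|M\|>0$. Let $h$ be the critical exponent of $\rho$. It is the Hausdorff dimension of the limit set for the visual metric \cite{Coornaert}.

Suppose that $\rho$ preserves a convex copy $H$ of $\HH^n$. Then $\Gamma\backslash H$ is a hyperbolic $n$-manifold homotopy equivalent to $M$, hence closed. The projection $X\to H$ is equivariant and $1$-Lipschitz, so $\Vol(\rho)\geq\Vol(\Gamma\backslash H)=v_n\|M\|$, and equality holds in \eqref{eq:MW}.

The converse takes three steps. In the first we compute $\eta_R$ on simplices where $|c|$ is almost maximal. In the second we bound $\eta_R$ in terms of $h$ on chains that are almost cycles. In the third we compare the two on the link of a vertex in an efficient cycle.

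\subsection*{Step 1: Almost Maximal Simplices Are Almost Regular}

For a tuple $\underline z=(z_1,\dots,z_k)$ with $k\geq2$, let
$$
r(\underline z):=\min_{i\neq j}\,(z_i|z_j)_o
$$
be the least Gromov product at $o$. In the upper half-space model, consider the regular ideal simplex with $\xi_0=\infty$ and with $\xi_1,\dots,\xi_n$ at mutual Euclidean distance $1$. Let $p_j(u)$ be the point at height $e^u$ above $\xi_j$, and let $V(u)$ be the volume of the simplex $(\xi_0,p_1(u),\dots,p_n(u))$. Integration in the vertical direction gives
\begin{equation}\label{eq:V}
V(u)\sim V_0\,e^{-(n-1)u}\quad(u\to\infty)\,,\qquad V_0>0\,.
\end{equation}

\begin{proposition}\label{prop:regular}
Let $\underline z^\nu\in\Gamma^n$ satisfy $c(o,\underline z^\nu)\to\varepsilon v_n$, where $\varepsilon=\pm1$, and put $r_\nu=r(\underline z^\nu)$. Then
\begin{enumerate}
\item $r_\nu\to\infty$, and $(z^\nu_i|z^\nu_j)_o-r_\nu\to0$ for all $1\leq i<j\leq n$;
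\item $\eta_{r_\nu-u}(\underline z^\nu)\to\varepsilon\,(V(u-1)-V(u))$ for every $u\in\RR$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may pass freely to subsequences. Replacing $\omega$ by $-\omega$ if necessary, we assume that $\varepsilon=1$. Put $z_0^\nu=o$ and apply \S~\ref{sec:simplices} to $\sigma_\nu=[z_0^\nu,\dots,z_n^\nu]$.

\smallskip\noindent\emph{Choice of a parameter.} By \eqref{eq:area} and \eqref{eq:c}, $\mu_\nu(\Delta)\to v_n$. So the nonnegative function $v_n-J_\nu I_\nu$ has mean tending to zero for the probability measure $Q_\nu^{-n-1}dt/I_\nu$. By Lemma~\ref{lem:thick} there is $\epsilon_0>0$ such that $\mu_\nu\{\theta_\nu>\epsilon_0\}\geq v_n/2$ for large $\nu$. This set has probability at least $1/2$. We can thus find smooth points $w_\nu$ with
$$
\theta_\nu(w_\nu)>\epsilon_0\,,\qquad J_\nu(w_\nu)I_\nu\to v_n\,.
$$
By Lemma~\ref{lem:thick} and quasiconvexity, $x_\nu=\sigma_\nu(w_\nu)$ is at bounded distance from the orbit. We translate each configuration by an element of $\Gamma$ so that $x_\nu$ converges. From now on, the Gromov products and the balls in the statement are based at the translated point $z_0^\nu$.

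\smallskip\noindent\emph{The comparison simplices.} Identify each space $E$ isometrically with $\RR^n$. The vertices $\hat\xi^\nu_i$ of $\widehat S_\nu:=\widehat S_{w_\nu}$ converge in the closed unit ball of $\RR^{n+1}$. Since $\theta_\nu(w_\nu)>\epsilon_0$, the projections $S_\nu$ converge to a nondegenerate simplex $S$ with the origin in its interior. Denote its vertices by $\xi_i$.

All the terms of \eqref{eq:chain} tend to $v_n$. As $U\geq a$ is bounded below, comparing the two double integrals shows that $b$ vanishes in the limit. Thus $\hat\xi^\nu_i\to(\xi_i,0)$. Hyperbolic volume is continuous at nondegenerate simplices, so $\Vol(S)=v_n$, and $S$ is regular and ideal by \cite{HM}. In particular $d(x_\nu,z_i^\nu)\to\infty$ for every $i$.

\smallskip\noindent\emph{Convergence to an isometric embedding.} Rescale so that $f^\nu_i(x_\nu)=1$. Then $w_\nu$ has coordinates $s_i$ and stays in a compact subset of the interior of $\Delta$. On $\Delta$, the function $Q_\nu$ is $q_\nu$ written in the barycentric coordinates of $S_\nu$. For $t\in\Delta$ put
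$$
\hat p_\nu(t)=\sum t_i\hat\xi_i^\nu\,,\qquad\widehat Q_\nu(t)=\sqrt{1-|\hat p_\nu(t)|^2}\,,\qquad p(t)=\sum t_i\xi_i\,.
$$
Since $\Lambda_\nu$ is $1$-Lipschitz,
\begin{equation}\label{eq:lower}
Q_\nu(t)=f^\nu_t(\sigma_\nu(t))\geq\widehat Q_\nu(t)\cosh d\big(\Lambda_\nu\sigma_\nu(t),\hat p_\nu(t)\big)\geq\widehat Q_\nu(t)\,.
\end{equation}
The hyperplanes containing $\widehat S_\nu$ converge to $\RR^n\times\{0\}$. Therefore
$$
\int_{S_\nu}\widehat Q_\nu^{-n-1}d\xi=(1+o(1))\Vol(\widehat S_\nu)\longrightarrow v_n\,,
$$
and by \eqref{eq:chain} the integral of $Q_\nu^{-n-1}$ has the same limit. So along a subsequence $Q_\nu$ converges almost everywhere to
$$
Q_\infty(t)=\Big(\big(\textstyle\sum t_i\big)^2-\big|\sum t_i\xi_i\big|^2\Big)^{1/2}\,.
$$
By concavity, $Q_\nu$ and $\nabla Q_\nu$ converge locally uniformly in the open orthant.

We have $\langle t,\nabla Q_\infty(t')\rangle=Q_\infty(t)\cosh d(p(t),p(t'))$. Hence \eqref{eq:two} gives
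$$
\limsup d(\sigma_\nu(t),\sigma_\nu(t'))\leq d(p(t),p(t'))
$$
for interior points $t,t'$. On the other hand $\Lambda_\nu\sigma_\nu(t)\to p(t)$ by \eqref{eq:lower}, which gives the opposite bound for the lower limit. By \eqref{eq:lip} the $\sigma_\nu$ are uniformly Lipschitz on compact subsets of the interior. As $X$ is proper, they converge there to $\tau\circ p$, where $\tau:S\cap\HH^n\to X$ is an isometric embedding.

The points $z_i^\nu$ converge to points $\zeta_i\in\partial X$, and $\log f_i^\nu$ converges to a Busemann function of $\zeta_i$. Its value at $\tau(p(t))$ is $\log\partial_iQ_\infty(t)$, which is the Busemann function of $\xi_i$ at $p(t)$. Thus $\tau$ maps rays to $\xi_i$ onto rays to $\zeta_i$.

In a proper $\CAT$ space, geodesics and Gromov products depend continuously on distinct endpoints in $X\cup\partial X$. Their limits can therefore be computed in the regular simplex $S$. Apply this to
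$$
(z_i^\nu|z_j^\nu)_{z_0^\nu}=d(z_0^\nu,x_\nu)-(z_0^\nu|z_i^\nu)_{x_\nu}-(z_0^\nu|z_j^\nu)_{x_\nu}+(z_i^\nu|z_j^\nu)_{x_\nu}\,.
$$
We obtain assertion 1. We also see that the point of $[z_0^\nu,z_j^\nu]$ at distance $r_\nu-u$ from $z_0^\nu$ tends to $\tau(p_j(u))$.

\smallskip\noindent\emph{The cocycle on the limit.} Orient $S$ by $(\xi_0,\dots,\xi_n)$, and let $\Delta'$ be a positively oriented affine simplex in the interior of $\Delta$. By \eqref{eq:area} and \eqref{eq:chain},
$$
\Vol(\sigma_\nu|_{\Delta\smallsetminus\Delta'})\leq v_n-\frac{v_n}{I_\nu}\int_{\Delta'}Q_\nu^{-n-1}dt\longrightarrow v_n-\Vol(p(\Delta'))\,.
$$
Since $\omega(\sigma_\nu)\to v_n$, Lemma~\ref{lem:omega} gives $\omega(\tau\circ p|_{\Delta'})\geq\Vol(p(\Delta'))$, and so equality holds. The image of $\tau$ is closed and convex. Hence $\tau\circ p|_{\Delta'}$ is, up to reparametrization, the barycentric simplex on its vertices. As $c$ is alternating and continuous, we conclude that $\tau^*c=\Vol_n$ on $(S\cap\HH^n)^{n+1}$.

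It follows that $\eta_{r_\nu-u}(\underline z^\nu)$ tends to the signed volume of the prism from $(p_j(u))_j$ to $(p_j(u-1))_j$. Cone the boundary of this prism to $\xi_0$. The lateral faces give degenerate simplices, and what remains is $V(u-1)-V(u)$.\qed
\end{proof}

\subsection*{Step 2: An Isoperimetric Inequality on Spheres}

This is the step in which Poincar\'e duality is used.

\begin{proposition}\label{prop:iso}
Let $0<\lambda<\min(n,h)$. There are constants $C$ and $R_0$, and for each $T\geq1$ a constant $C_T$, with the following property. Let $R\geq R_0$, and let $A\in C_{n-1}(\Gamma)$ be supported on tuples with $r\geq R+T$. Then
$$
|\eta_R(A)|\leq Ce^{-\lambda T}\|A\|_1+C_T\|\partial A\|_1\,.
$$
\end{proposition}

Let $Z$ be a metric neighborhood of the orbit, of finite radius, which contains all geodesics between orbit points. Consider cochains $\beta_R$ on $Z$ depending on $R\geq0$. We say that they \emph{decay at rate $\lambda$} if for every $D$ there is a constant $C(D)$, independent of $R$, such that
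$$
|\beta_R(\underline x)|\leq C(D)\,e^{-\lambda(|x|-R)}\,,\qquad\text{and}\qquad\beta_R(\underline x)=0\ \text{ if }|x|\leq R-C(D)\,,
$$
whenever $\underline x$ is a tuple of diameter at most $D$ with a vertex $x$. We fix a Cayley graph of $\Gamma$ and use the same term for functions on its vertices or edges.

The cocycles $\Omega_R:=\delta\eta_R$ decay at rate $n$. Indeed, they are bounded by $2v_n$ and vanish on $B(o,R)$. Moreover, by comparison with $\HH^2$, the maps $\pi_R$ and $\pi_{R+1}$ send $\underline x$ to a set of diameter at most $C(D)e^{-(|x|-R)}$, so that \eqref{eq:small} applies.

\begin{lemma}\label{lem:flow}
If $a_R:\Gamma\to\RR$ decays at rate $n$, then $a_R=\partial\psi_R$ for infinite $1$-chains $\psi_R$ of the Cayley graph which decay at rate $\lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal O_K(\gamma)$ be the set of limit points $\zeta$ such that the ray $[o,\zeta)$ meets $B(\gamma,K)$, and let $\mathfrak m$ be the Patterson--Sullivan measure based at $o$. By the shadow lemma \cite{Coornaert}, for every large $K$ the ratio $\mathfrak m(\mathcal O_K(\gamma))/e^{-h|\gamma|}$ lies between two positive constants. Fix such a $K$.

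For $\zeta\in\mathcal O_K(\gamma)$ choose, measurably in $\zeta$, a geodesic ray $l_{\gamma,\zeta}$ of the Cayley graph from $\gamma$ to $\zeta$. As a chain it has boundary $-\gamma$. Set
$$
\psi_R:=-\sum_\gamma\frac{a_R(\gamma)}{\mathfrak m(\mathcal O_K(\gamma))}\int_{\mathcal O_K(\gamma)}l_{\gamma,\zeta}\,d\mathfrak m(\zeta)\,.
$$
By stability of quasigeodesics there is $K'$ with the following property: if $l_{\gamma,\zeta}$ passes through $\gamma'$, then $\zeta\in\mathcal O_{K'}(\gamma')$ and $\gamma$ is within $K'$ of $[o,\gamma']$. For a given $\gamma'$, each unit interval contains $|\gamma|$ for a bounded number of such $\gamma$. Put $k=|\gamma'|-R$. The coefficient of $\psi_R$ on an edge at $\gamma'$ is then a finite sum, bounded by
$$
C\sum_{-C\leq j\leq k+C}e^{-nj}e^{-h(k-j)}\,.
$$
This is at most $C'e^{-\lambda k}$, and it vanishes if $k<-2C$. By construction $\partial\psi_R=a_R$.\qed
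\end{proof}

\begin{lemma}\label{lem:primitive}
On $Z$ we have $\Omega_R=\delta\beta_R$ for cochains $\beta_R$ which decay at rate $\lambda$.
\end{lemma}

\begin{proof}
Extend the chain complex of the Cayley graph to a resolution of $\RR$ of length $n$ by finitely generated projective $\RR\Gamma$-modules. Since $\Gamma$ is an orientable Poincar\'e duality group of dimension $n$, the $\RR\Gamma$-dual of this complex is again a projective resolution $F_\bullet$ of $\RR$ \cite[VIII.10]{Brown}. The modules $F_n$ and $F_{n-1}$ consist of the finitely supported functions on vertices and on edges, and $F_n\to F_{n-1}$ is the coboundary of the graph. Its transpose is the boundary map on infinite $1$-chains.

Choose an equivariant chain homotopy equivalence between $F_\bullet$ and $C_\bullet(\Gamma)$, and an equivariant map $Z\to\Gamma$ at bounded distance from the identity. Together with a prism operator, these give equivariant chain maps $\Phi:C_\bullet(Z)\to F_\bullet$ and $\Psi:F_\bullet\to C_\bullet(Z)$, and an equivariant homotopy $\mathcal K$ with
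$$
\mathrm{Id}-\Psi\Phi=\partial\mathcal K+\mathcal K\partial\,.
$$
There are finitely many $\Gamma$-orbits of tuples in $\Gamma$ of given length and bounded diameter. Hence $\Phi_{n-1}$, $\Psi_n$ and $\mathcal K_{n-1}$ send a basis element of diameter at most $D$ to a chain of norm at most $C(D)$, supported within distance $C(D)$ of that element. Composition with these maps thus preserves rates of decay.

Apply Lemma~\ref{lem:flow} to $a_R=\Omega_R\circ\Psi_n$, and put
$$
\beta_R:=\psi_R\circ\Phi_{n-1}+\Omega_R\circ\mathcal K_{n-1}\,.
$$
These cochains decay at rate $\lambda$, and $\delta\beta_R=\Omega_R\circ(\Psi\Phi+\mathcal K\partial)=\Omega_R$.\qed
\end{proof}

\begin{proof}[of Proposition~\ref{prop:iso}]
Put $s=R+T$. As triangles are thin, $\pi_s$ maps a tuple with $r\geq s$ to a tuple on the sphere of radius $s$, of diameter at most a universal constant $D_0$. Let $R_0$ be the constant $C(D_0)$ in the decay of $\beta_R$, and let $P=P_{\pi_{R-R_0},\pi_s}$. In $C_\bullet(Z)$ we have
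$$
\pi_sA-\pi_{R-R_0}A=\partial PA+P\partial A\,.
$$
The cochain $\eta_R-\beta_R$ is a cocycle, and it vanishes on $\pi_{R-R_0}A$. Since $s\geq R+1$, we obtain
$$
\eta_R(A)=\eta_R(\pi_sA)=\beta_R(\pi_sA)+(\eta_R-\beta_R)(P\partial A)\,.
$$
The first term is at most $C(D_0)e^{-\lambda T}\|A\|_1$ in absolute value. The tuples of $P\partial A$ have diameter at most $T+R_0+D_0$. On them $|\eta_R-\beta_R|$ is bounded by a constant which depends on $T$ but not on $R$.\qed
\end{proof}

\subsection*{Step 3: The Critical Exponent Is $n-1$}

\begin{proposition}\label{prop:exponent}
If $\Vol(\rho)=v_n\|M\|$, then $h\leq n-1$.
\end{proposition}

\begin{proof}
Choose alternating cycles in $C_n(\Gamma)_\Gamma$ which represent $[M]$ and whose norms tend to $\|M\|$. Each orbit of tuples has a unique representative with first vertex $o$. So we can write these cycles as $\sum a_\nu(\underline z)\,(o,\underline z)$ with $\underline z\in\Gamma^n$. For an alternating chain, the cycle condition says that the sum of the coefficients over any one of the variables vanishes. Hence the link
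$$
A^\nu:=\sum a_\nu(\underline z)\,\underline z\in C_{n-1}(\Gamma)
$$
is a cycle, and $\|A^\nu\|_1\to\|M\|$.

By \eqref{eq:c} we have $\sum a_\nu(\underline z)c(o,\underline z)=v_n\|M\|$. Thus, outside a set of tuples whose total weight $\sum|a_\nu|$ tends to zero, $\mathrm{sign}(a_\nu(\underline z))\,c(o,\underline z)$ tends uniformly to $v_n$. Proposition~\ref{prop:regular} applies to every sequence of these remaining tuples.

For $s\in\RR$ let $\chi_s$ be the indicator function of $[s,s+1)$, and set
$$
A^\nu_s:=\sum a_\nu(\underline z)\,\chi_s(r(\underline z))\,\underline z\,.
$$
Then $\int\|A^\nu_s\|_1ds=\|A^\nu\|_1$. Because $n\geq3$, the function $r$ is also defined on the faces $\partial_j\underline z$. Since $\partial A^\nu=0$,
$$
\partial A^\nu_s=\sum_{\underline z,\,j}(-1)^{j-1}a_\nu(\underline z)\big(\chi_s(r(\underline z))-\chi_s(r(\partial_j\underline z))\big)\,\partial_j\underline z\,.
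$$
The first assertion of Proposition~\ref{prop:regular} now gives
$$
\int\|\partial A^\nu_s\|_1\,ds\leq2\sum_{\underline z,\,j}|a_\nu(\underline z)|\min\big(1,|r(\underline z)-r(\partial_j\underline z)|\big)\longrightarrow0\,.
$$
Fix $T\geq1$. The two assertions of that proposition and the bound $|\eta_R|\leq nv_n$ give
$$
\int_{R_0+T}^\infty\eta_{s-T}(A^\nu_s)\,ds\longrightarrow\|M\|\int_T^{T+1}\big(V(u-1)-V(u)\big)\,du\,.
$$
Apply Proposition~\ref{prop:iso} to $A_s^\nu$ with $R=s-T$, integrate in $s$ and let $\nu\to\infty$. After dividing by $\|M\|>0$ we get
$$
\int_T^{T+1}\big(V(u-1)-V(u)\big)\,du\leq Ce^{-\lambda T}\qquad(T\geq1)\,.
$$
By \eqref{eq:V} the left hand side is asymptotic to a positive multiple of $e^{-(n-1)T}$. So $\lambda\leq n-1$ for every $\lambda<\min(n,h)$, which means that $h\leq n-1$.\qed
\end{proof}

We conclude with the following theorem of Bonk and Kleiner \cite[Theorem 1.2]{BK}, which builds on work of Bourdon \cite{Bourdon}. Let a group act isometrically, properly discontinuously and quasiconvex cocompactly on a $\CAT$ space. If the Hausdorff and topological dimensions of the limit set are both equal to $k\geq2$, then the group preserves a convex subset isometric to $\HH^{k+1}$.

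In our case the limit set is homeomorphic to $\partial\Gamma$. Its topological dimension is $\mathrm{cd}(\Gamma)-1=n-1$ by Bestvina and Mess \cite{BM}. Its Hausdorff dimension $h$ is therefore at least $n-1$. If equality holds in \eqref{eq:MW}, then $h=n-1$ by Proposition~\ref{prop:exponent}, and $\rho$ preserves a convex copy of $\HH^n$. Theorem~\ref{thm:main} is proved.

\begin{proof}[of Corollary~\ref{cor:manifold}]
The universal cover $X$ is a proper $\CAT$ space, $M$ is aspherical, and the deck action $\rho$ is quasiconvex. Being a manifold, $X$ is geodesically complete \cite[II.5.12]{BH}. By the structure theory of Lytchak and Nagano \cite{LN}, $M$ has an open subset which is locally bi-Lipschitz to $\RR^n$ and whose complement is $\mathcal H^n$-null. Let $\sum a_i\sigma_i$ be a Lipschitz fundamental cycle of $M$. The degree formula for Lipschitz maps in these charts gives, for almost every $x$,
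$$
1=\sum a_i\deg(\sigma_i,x)\leq\sum|a_i|\,\#\sigma_i^{-1}(x)\,.
$$
Hence $\mathcal H^n(M)\leq\Vol(\rho)\leq v_n\|M\|$. If equality holds, then $X$ contains an isometric copy of $\HH^n$ by Theorem~\ref{thm:main}. This copy is closed, and it is open by invariance of domain, so $X=\HH^n$. The converse is the formula of Gromov and Thurston.\qed
\end{proof}

\begin{proof}[of Corollary~\ref{cor:degree}]
We have
$$
|\deg f|\,\mathcal H^n(M)\leq|\deg f|\,v_n\|M\|\leq v_n\|N\|=\Vol(N)\,.
$$
If equality holds, then $\deg f\neq0$ and $M$ is hyperbolic by Corollary~\ref{cor:manifold}. By \cite[Theorem 6.4]{Thurston} (see also \cite{BBI}), $f$ is then homotopic to a local isometry. The converse is clear.\qed
\end{proof}

\end{document}
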